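\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{Smooth equivalence of singular holomorphic foliations\\ and an obstruction to rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider germs of holomorphic foliations by curves with an isolated singularity in $\C^n$, up to $C^\infty$ diffeomorphisms. We prove that smoothly equivalent germs are formally equivalent, up to complex conjugation. For $n=2$ this solves the differentiable equisingularity problem, previously settled for foliations of second type. We then show that for $n=2$ smoothly equivalent germs are even holomorphically equivalent, up to conjugation, outside one explicit class defined by non-linearizable saddles. Finally, we construct an example showing that this exception cannot be dropped.
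\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks how much of a singular holomorphic foliation is remembered by its underlying $C^\infty$ structure. A holomorphic vector field with an isolated zero at $0\in\C^n$ foliates a punctured neighborhood of the origin by complex curves. Two such foliations are \emph{smoothly equivalent} if a germ of a real $C^\infty$ diffeomorphism takes the leaves of one to the leaves of the other. Complex conjugation is such a diffeomorphism, so holomorphic invariants can at best be recovered up to conjugation.

For $n=2$, the basic discrete invariant of a foliation is its reduction of singularities by blow-ups \cite{Sei}. Camacho, Lins Neto and Sad \cite{CLS} proved that it is a topological invariant for generalized curves, that is, for foliations whose reduction has no saddle-nodes. For general foliations one has to ask whether it is at least a \emph{differentiable} invariant. Rosas \cite{Ros} showed that the algebraic multiplicity is preserved by $C^1$ equivalences. Mol and Rosas \cite{MR} proved that $C^\infty$ equivalences match formal separatrices, and deduced equisingularity for foliations of second type, a class in which saddle-nodes are allowed only in special position. As far as we know, the general case has remained open. So has the stronger question of whether the smooth type determines the formal or the holomorphic type. For resonant saddles, rigidity results of this kind go back to Martinet and Ramis \cite{MaRa}. The topological type does not suffice, since there are topologically trivial families of holomorphically distinct foliations \cite{Mat}.

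Our approach comes from the work of Bolsinov and Izosimov \cite{BI} on focus-focus singularities of integrable systems. They found which diffeomorphisms of the base of the fibration $(u,v)\mapsto uv$ lift to the total space. Their method is to expand in the holomorphic and antiholomorphic variables, treated as independent, and to factor the resulting series. It shows that a singular point equips the base with a complex structure, up to sign. The mismatch between two such structures, a number $\mu$, is then a smooth invariant. We carry out both steps for an arbitrary foliation, with the leaf space in the role of the base. The first step gives the following result.

\begin{maintheorem}[=Theorem \ref{thm:formal}]
Smoothly equivalent foliations by curves with an isolated singularity at $0\in\C^n$, $n\ge2$, are formally equivalent, up to complex conjugation. In particular, for $n=2$ they have the same reduction of singularities.
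\end{maintheorem}

In the second step, $\mu$ becomes a function on a neighborhood of the singular point. We show that $|\mu|^2$ is a smooth first integral, and that if it vanishes, then the equivalence can be pushed along the leaves to a holomorphic one. Very few foliations have a non-constant first integral, and this leads to our main result. A foliation in $\C^2$ is of \emph{Cremer type} if its reduction consists of saddles only, and the non-linearizable saddles are exactly those with irrational eigenvalue ratio, of which there is at least one (Definition \ref{def:cremer}).

\begin{maintheorem}[=Theorem \ref{thm:rigid}]
Let $\F$ be a singular holomorphic foliation at $0\in\C^2$ which is not of Cremer type. Then every holomorphic foliation smoothly equivalent to $\F$ is holomorphically equivalent to $\F$ or to its complex conjugate.
\end{maintheorem}

There is no genericity assumption here: dicritical components and saddle-nodes in any position are allowed. The theorem applies, for instance, to every polynomial vector field with algebraic coefficients (Corollary \ref{cor:alg}). The one exception it makes is necessary.

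\begin{maintheorem}[=Theorem \ref{thm:example}]
There are two saddles in $\C^2$ which are smoothly equivalent, but not holomorphically equivalent, even up to complex conjugation.
\end{maintheorem}

We do not claim that rigidity fails for every foliation of Cremer type, and we do not determine for which of them it does.

Besides \cite{BI}, we use several earlier ideas. Ephraim \cite{Eph} complexified Taylor series to compare smooth and analytic equivalence of analytic sets. Invariant Beltrami forms are a standard tool for transversely holomorphic foliations \cite{GGS}. The propagation of first integrals and logarithmic forms along the exceptional divisor in Section \ref{sec:integrals} follows Mattei and Moussu \cite{MM} and Paul \cite{Paul}.

\section{Basic definitions and facts on singular foliations}\label{sec:basic}

Throughout, a \emph{foliation} $\F$ is given by a germ of a holomorphic vector field $v$ with an isolated zero at $0\in\C^n$, $n\ge 2$, taken up to multiplication by a unit. A second foliation $\G$ is given by a vector field $w$. For $n=2$ we also use holomorphic $1$-forms $\omega$ and $\eta$, with isolated zeros, which annihilate $v$ and $w$ respectively. We write $\sigma(z)=\bar z$. The image $\sigma(\G)$ is again a holomorphic foliation, called the \emph{conjugate} of $\G$. Smooth always means $C^\infty$, and flat means having zero Taylor series.

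\begin{definition}
A \emph{smooth} (respectively, \emph{holomorphic}) \emph{equivalence} from $\F$ to $\G$ is a germ of a smooth (respectively, holomorphic) diffeomorphism of $(\C^n,0)$ taking leaves of $\F$ to leaves of $\G$. A \emph{formal equivalence} is an invertible $\psi\in\C[[z]]^n$ with $\psi(0)=0$ such that $v(\psi)$ is a unit multiple of $w\circ\psi$. The foliation $\F$ is \emph{rigid} if every foliation smoothly equivalent to it is holomorphically equivalent to $\F$ or to $\sigma(\F)$.
\end{definition}

For the rest of this section $n=2$. The facts quoted without a specific reference can be found in \cite{IY,MM}. By Seidenberg's theorem \cite{Sei}, after finitely many blow-ups the exceptional divisor $E$ is a tree of spheres with the following properties. Each component is either invariant or everywhere transverse to the lifted foliation. Each singular point has eigenvalues proportional to $(1,-\lambda)$, where $-\lambda$ is not a positive rational number. We fix the minimal such \emph{reduction} with at least one blow-up.

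A singular point with $\lambda>0$ is called a \emph{saddle}. It is \emph{resonant} if $\lambda$ is rational, and \emph{irrational} otherwise. In suitable coordinates, a saddle is generated by
\begin{equation}\label{saddle}
x\,\partial_x-\lambda y\,(1+e(x,y))\,\partial_y,\qquad e(0)=0,
\end{equation}
and after rescaling we may assume that $|e|<1/2$ on the closed unit bidisc. The holonomy of the separatrix $\{y=0\}$ is a germ of a biholomorphism of the transversal $\{x=1\}$ with multiplier $e^{-2\pi i\lambda}$. The saddle is \emph{linearizable} if one can achieve $e=0$ by a holomorphic equivalence.

\begin{theorem}[Mattei and Moussu \cite{MM}]\label{thm:MM}
\begin{enumerate}
\item A saddle is linearizable if and only if the holonomy of one of its separatrices is holomorphically linearizable.
\item If $\F$ has a non-constant formal first integral, then it has a holomorphic first integral $f$, $f(0)=0$, such that the ring of all formal first integrals is $\C[[f]]$.
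\end{enumerate}
\end{theorem}

We also need a standard description of the leaves near singular points of the reduction.

\begin{lemma}\label{lem:leaves}
\begin{enumerate}
\item If a singular point of the reduction is not a saddle, then all nearby leaves accumulate at it.
\item Let $T$ be an arbitrarily small disc transverse to the separatrix $\{y=0\}$ of a saddle. Then every point close enough to the saddle and outside $\{x=0\}$ is joined to $T$ by a path in a leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda\notin[0,\infty)$, then a suitable complex multiple of the vector field has a contracting real flow. If $\lambda=0$, we use Dulac's form $x^{k+1}\partial_x+(y+xR(x,y))\partial_y$. The function $X=-1/(kx^k)$ moves with unit speed in complex time. Follow the time ray $\tau e^{\pm3\pi i/4}$, $\tau\ge0$, whose sign is that of $\mathrm{Im}\,X$. Then $|X|$ stays above $1/\sqrt2$ times its initial value and tends to infinity, while $d|y|/d\tau\le-|y|/\sqrt2+C|x|$. So the trajectory tends to the origin.

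For a saddle, lift the radial segment from $x$ to $x/|x|$ to the leaf through $(x,y)$. Along this lift $|y|$ decreases, and at the endpoint $(x/|x|,y_1)$ we have
\begin{equation}\label{radial}
|y_1|\le |y|\,|x|^{\lambda/2}.
\end{equation}
It remains to follow a path of bounded length in the separatrix to reach $T$.
\end{proof}

\begin{definition}\label{def:cremer}
A foliation in $\C^2$ is of \emph{Cremer type} if its reduction has the following properties:
\begin{enumerate}
\item all components of $E$ are invariant, and all singular points are saddles;
\item all resonant saddles are linearizable;
\item there are irrational saddles, and none of them is linearizable.
\end{enumerate}
\end{definition}

\section{Smooth equivalences of holomorphic foliations}

The Taylor series at $0$ of a smooth germ $h$ is denoted by $\hat h$. It belongs to the unique factorization domain $\C[[z,\bar z]]$. We write $(z)$ and $(\bar z)$ for the prime ideals generated by $z_1,\dots,z_n$ and by $\bar z_1,\dots,\bar z_n$.

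\subsection{The formal classification theorem}

In this section we show that the holomorphic part of the Taylor series of a smooth equivalence is itself an equivalence.

\begin{theorem}\label{thm:formal}
Let $\phi$ be a smooth equivalence from $\F$ to $\G$. After replacing $(\phi,\G)$ by $(\sigma\circ\phi,\sigma(\G))$ if necessary, all components of $\hat\phi$ belong to $(z)$, and $\psi(z):=\hat\phi(z,0)$ is a formal equivalence from $\F$ to $\G$.
\end{theorem}

\begin{remark}
If $\F$ and $\G$ are both given by the level sets of $uv$, this says that the induced map of the base is formally divisible by the base coordinate or by its conjugate. This is the necessary condition for liftability found in \cite{BI}.
\end{remark}

The proof relies on a division lemma.

\begin{lemma}\label{lem:div}
Let $g=(g_1,\dots,g_n)$ be smooth complex-valued germs such that $|g(z)|\ge c|z|^k$ for some $c,k>0$, and such that $\hat g_1,\dots,\hat g_n$ have no common factor. If a smooth germ $h=(h_1,\dots,h_n)$ is proportional to $g$ outside the origin, then $h=pg$ for a smooth germ $p$.
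\end{lemma}

\begin{proof}
We have $\hat h_i\hat g_j=\hat h_j\hat g_i$, so $\hat h=\hat p_0\hat g$ for some series $\hat p_0$. By Borel's theorem it is the Taylor series of a smooth germ $p_0$. Then $h-p_0g$ is flat and proportional to $g$. The coefficient of proportionality is $\langle h-p_0g,g\rangle/|g|^2$, which is smooth and flat by the lower bound on $|g|$.
\end{proof}

The lemma applies to the components of a holomorphic vector field or $1$-form with an isolated zero. It also applies to their conjugates, and to their compositions with smooth diffeomorphisms.

\begin{proof}[Proof of Theorem \ref{thm:formal}]
The complexified tangent plane to a leaf of $\F$ is spanned by $v$ and $\bar v$, and similarly for $\G$. Hence, by Lemma \ref{lem:div},
\begin{equation}\label{pq}
v(\phi)=p\cdot w\circ\phi,\qquad v(\bar\phi)=q\cdot\overline{w\circ\phi}
\end{equation}
with smooth $p$ and $q$. So $\phi$ takes the bivector $v\wedge\bar v$ to a smooth multiple of $w\wedge\bar w$. The same holds for $\phi^{-1}$, so the factor does not vanish at $0$.

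Let $I_v\subset\C[[z,\bar z]]$ be the ideal generated by the components of $v$. The coefficients of $v\wedge\bar v$ generate the product $I_v\bar I_v$. Therefore
\[
\hat\phi^*(I_w\bar I_w)=I_v\bar I_v .
\]
Since the zeros of $v$ and $w$ are isolated, the minimal primes over each of these two products are $(z)$ and $(\bar z)$. So $\hat\phi^*$ either preserves or interchanges these two ideals. Composing with $\sigma$ if necessary, we may assume that it preserves them.

Then $d\phi(0)$ is complex linear, and hence $\psi$ is invertible. Setting $\bar z=0$ in the first of equations \eqref{pq}, we obtain
\[
v(\psi)=\hat p(z,0)\cdot w\circ\psi .
\]
The components of $v(\psi)$ generate the same ideal as those of $v$, so they have no common factor. Thus $\hat p(z,0)$ is a unit, as required.
\end{proof}

Formal equivalences lift to blow-ups and preserve eigenvalue ratios. This gives the following.

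\begin{corollary}
Smoothly equivalent foliations in $\C^2$ have isomorphic reductions of singularities. The isomorphism respects the self-intersections and the invariance of components, as well as the formal types of singular points, the latter up to simultaneous complex conjugation.
\end{corollary}

From now on, smooth equivalences are normalized as in Theorem \ref{thm:formal}.

\subsection{The transverse Beltrami coefficient}

In this section $n=2$. We measure the mismatch between the transverse complex structures of $\F$ and $\phi^*\G$. The form $\phi^*\eta$ annihilates $v$ and $\bar v$. Applying Lemma \ref{lem:div} to its parts of type $(1,0)$ and $(0,1)$, we get
\begin{equation}\label{ab}
\phi^*\eta=a\,\omega+b\,\bar\omega
\end{equation}
with smooth $a$ and $b$.

\begin{proposition}\label{prop:mu}
\begin{enumerate}
\item We have $a(0)\ne0$ and $b(0)=0$, so that $\mu:=b/a$ is a smooth germ vanishing at $0$.
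\item The function $|\mu|^2$ is a first integral of $\F$. If $\omega/f$ is closed for some holomorphic $f$, then $\mu\bar f/f$ is a first integral on $\{f\neq0\}$.
\item If $\F$ has no non-constant holomorphic first integral, then $\mu$ is flat at $0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Setting $\bar z=0$ in the $(1,0)$-part of \eqref{ab} gives $\psi^*\eta=\hat a(z,0)\,\omega$. The coefficients of $\psi^*\eta$ have no common factor, so $a(0)\ne0$. The $(0,1)$-part reads $b\,\bar\omega=\sum_j(\eta_j\circ\phi)\,\bar\partial\phi_j$, where $\eta_j$ are the coefficients of $\eta$. The Taylor series of its right-hand side has coefficients in the prime ideal $(z)$, and that of $\bar\omega$ does not. So $\hat b\in(z)$.

Near a regular point, write $\omega=k\,d\zeta$ and $\eta=k'd\zeta'$, where $\zeta$ and $\zeta'$ are local holomorphic first integrals. Then $\zeta'\circ\phi=\chi(\zeta)$ for a local diffeomorphism $\chi$ of $\C$, which is the analogue of a gluing map in \cite{BI}. Substituting into \eqref{ab}, we find
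\[
\mu\,\frac{\bar k}{k}=\frac{\partial\chi/\partial\bar\zeta}{\partial\chi/\partial\zeta}.
\]
The right-hand side is constant on leaves. This proves the second statement; in the closed case, take $k=f$.

Finally, write the Taylor series of $|\mu|^2$ as $\sum_\beta u_\beta(z)\bar z^\beta$. It is annihilated by $v$, and hence so is every $u_\beta$. If there is no non-constant holomorphic first integral, then all $u_\beta$ are constants by Theorem \ref{thm:MM}. A real series depending on $\bar z$ alone is constant. So $\hat\mu\,\bar{\hat\mu}=0$, and $\hat\mu=0$.
\end{proof}

\subsection{Transversely holomorphic equivalences}

Here $n$ is again arbitrary. We call $\phi$ \emph{transversely holomorphic} if all the vectors $\partial\phi/\partial\bar z_j$ are proportional to $w\circ\phi$ outside the origin. For $n=2$ this means that $\mu\equiv0$.

\begin{proposition}\label{prop:dbar}
If there is a transversely holomorphic smooth equivalence from $\F$ to $\G$, then there is a holomorphic one.
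\end{proposition}

\begin{proof}
By Lemma \ref{lem:div}, we have $\bar\partial\phi=(w\circ\phi)\,\alpha$, where $\alpha$ is a smooth $(0,1)$-form on a full neighborhood of the origin. Applying $\bar\partial$ again, we get
\[
0=\big((Dw\cdot w)\circ\phi\big)\,\alpha\wedge\alpha+(w\circ\phi)\,\bar\partial\alpha=(w\circ\phi)\,\bar\partial\alpha .
\]
So $\bar\partial\alpha=0$. By the Dolbeault lemma, there is a smooth germ $h$ with $\bar\partial h=-\alpha$ and $h(0)=0$. Let $W(t,z)$ be the local flow of $w$ in complex time, and put
\[
\Phi(z):=W\big(h(z),\phi(z)\big).
\]
The map $W$ is holomorphic and satisfies $\partial_tW=D_zW\cdot w=w\circ W$. Therefore
\[
\bar\partial\Phi=(w\circ\Phi)(\bar\partial h+\alpha)=0,\qquad v(\Phi)=(v(h)+p)\cdot w\circ\Phi ,
\]
with $p$ as in \eqref{pq}. Since $w(0)=0$ and $h(0)=0$, we also have $d\Phi(0)=d\phi(0)$. Thus $\Phi$ is a holomorphic equivalence.
\end{proof}

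\section{Rigidity in dimension two}

\begin{theorem}\label{thm:rigid}
Every foliation in $\C^2$ which is not of Cremer type is rigid.
\end{theorem}

By Proposition \ref{prop:dbar}, it remains to deal with the case when the first integral $|\mu|^2$ is not identically zero. We first describe the foliations for which this can happen, and then treat the two resulting classes in turn.

\subsection{Foliations with a continuous first integral}\label{sec:integrals}

\begin{proposition}\label{prop:structure}
Assume that $\F$ has a continuous first integral $u$ with $u(0)=0$, whose germ at $0$ is not zero.
\begin{enumerate}
\item All components of $E$ are invariant, all singular points are saddles, and all resonant saddles are linearizable.
\item If all saddles are resonant, then $\F$ has a non-constant holomorphic first integral.
\item If some irrational saddle is linearizable, then one can take $\omega=f\Omega$, where
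\begin{equation}\label{log}
\Omega=\sum_j\lambda_j\frac{df_j}{f_j},\qquad f=\prod_jf_j,\qquad \lambda_j>0,\quad f_j(0)=0 .
\end{equation}
Moreover, every continuous first integral defined on $\{f\neq0\}$ is, near the origin, a function of $s:=\sum_j\lambda_j\log|f_j|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We lift $u$ to the reduction, where it vanishes on $E$. Let $O\subset E$ be the set of points near which $u\equiv0$. It contains all non-invariant components, because nearby leaves cross them. By Lemma \ref{lem:leaves}, it also contains all singular points other than saddles.

Let $D$ be an invariant component, and let $D^*$ be $D$ with the singular points removed. Using flow boxes, we see that $O\cap D^*$ is open and closed in $D^*$. If $D^*\subset O$, then the saddles on $D$ belong to $O$ by Lemma \ref{lem:leaves}. Since $O$ is open and $E$ is connected, $O$ is either empty or equal to $E$. The second option is excluded by the hypothesis. So all components are invariant, all singular points are saddles, and $u$ has a non-zero germ on every transversal to $E$.

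Let $T_D$ be a transversal at a point of $D^*$, and let $H_D$ be the group of germs of biholomorphisms of $T_D$ which fix this point and preserve $u$. It contains the holonomy group of $D^*$. Suppose that $h\in H_D$ has $|h'(0)|\ne1$, or is tangent to the identity without being the identity. Then every nearby point tends to $0$ under forward or backward iteration of $h$; in the second case this is the Leau--Fatou flower theorem. This forces $u=0$ on $T_D$, a contradiction. Hence $h\mapsto h'(0)$ embeds $H_D$ into the unit circle.

In particular, $H_D$ is abelian, so the groups attached to different transversals to $D^*$ are canonically identified. Also, the holonomy of a resonant saddle has finite order. Such a saddle is linearizable by Theorem \ref{thm:MM}, and the first statement follows.

\smallskip
Now assume that all saddles are resonant. The holonomy group of $D^*$ is abelian and is generated by the local holonomies of the saddles on $D$, so it is finite. Consider a corner between $D=\{y=0\}$ and $D'=\{x=0\}$, with local first integral $t=x^py^q$, where $p$ and $q$ are coprime. Near the corner, $u$ is a function of $t$. Let $H$ be the group of germs in the variable $t$ preserving this function.

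Elements of $H_D$ commute with the local holonomy, which generates the group $\mathbb Z_q$ of rotations of $y$. So they descend to $H$. Conversely, every element of $H$ lifts. Thus
\[
H_D/\mathbb Z_q\simeq H\simeq H_{D'}/\mathbb Z_p .
\]
This gives an inclusion-preserving bijection between the finite subgroups of $H_D$ containing $\mathbb Z_q$ and those of $H_{D'}$ containing $\mathbb Z_p$. We call it \emph{transport}. Subgroups related by transport have the same invariant functions of $t$.

Choose a root $D_0$ of the tree $E$, and let $\Gamma_D$ initially be the holonomy group of $D^*$. Moving from the ends of the tree to the root, enlarge each $\Gamma_D$ by the transports of the groups of its children. The groups stay finite, because $H_D$ is abelian. Then, moving away from the root, replace each $\Gamma_D$ by the transport of the group of its parent. This can only enlarge it. We end up with finite groups which contain the holonomy groups and correspond to each other at all corners.

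Take a non-constant $\Gamma_{D_0}$-invariant holomorphic germ on $T_{D_0}$. It extends as a first integral along $D_0^*$, and across each saddle on $D_0$ as a function of $t$. On an adjacent component $D'$ it is $\Gamma_{D'}$-invariant, so the extension continues. Since $E$ is a tree, we get a holomorphic first integral near $E$, which descends to $(\C^2,0)$. This proves the second statement.

\smallskip
For the third statement, call $D$ \emph{round} if $u|_{T_D}$ is a function of $|y|$ for some holomorphic coordinate $y$. A component through a linearizable irrational saddle is round, because $u$ is invariant under an irrational rotation. If $D$ is round, then $H_D$ is exactly the group of rotations of $y$. So $dy/y$ extends to a closed meromorphic form $\Omega_D$ defining the foliation near $D^*$. Also, all saddles on $D$ are linearizable by Theorem \ref{thm:MM}.

In linearizing coordinates at such a saddle, with $D=\{y=0\}$, the ratio of $\Omega_D$ to $dy/y+\lambda\,dx/x$ is a holomorphic first integral equal to $1$ on $D$. If $\lambda$ is irrational, this ratio is identically $1$. If $\lambda=p/q$, it is a function of $x^py^q$, and we make it equal to $1$ by multiplying $y$ by a suitable unit depending on $x^py^q$. In both cases $\Omega_D$ extends across the saddle, and near the saddle $u$ is a function of $|y||x|^\lambda$. If the saddle is a corner, the second component $D'$ through it is therefore round as well, and $\Omega_{D'}=\Omega_D/\lambda$.

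Rescaling these forms along the tree, we obtain a closed meromorphic form $\Omega$ near $E$. It has no zeros, and it has simple poles with positive residues along $E$ and along the separatrices $\{f_j=0\}$ transverse to $E$. It descends to $(\C^2,0)$, where it differs from $\sum\lambda_jdf_j/f_j$ by a closed holomorphic form. The sum is not empty, since $\Omega$ has poles along $E$. Absorbing the difference into $f_1$, we get \eqref{log}.

Finally, consider a continuous first integral on $\{f\ne0\}$. On a punctured transversal near the given irrational saddle, it is invariant under an irrational rotation. So it is a function of $|y|$ there, and hence of $s$. Flow boxes and Lemma \ref{lem:leaves}, applied successively along the tree, join every point of $\{f\neq0\}$ close to the origin to this transversal within a leaf. Since $s$ is also a first integral, the claim follows.
\end{proof}

\subsection{Foliations with a holomorphic first integral}

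\begin{proposition}\label{prop:holint}
A foliation in $\C^2$ with a non-constant holomorphic first integral is rigid.
\end{proposition}

\begin{proof}
Let $\psi$ be the formal equivalence from $\F$ to $\G$ provided by Theorem \ref{thm:formal}. Then $\G$ has a non-constant formal first integral. By Theorem \ref{thm:MM}, the rings of formal first integrals of $\F$ and $\G$ are $\C[[f]]$ and $\C[[g]]$, with $f$ and $g$ holomorphic. So $g\circ\psi=\ell\circ f$ for an invertible series $\ell(t)$.

The function $f$ vanishes on its critical set. By the Nullstellensatz, for some $N\ge2$ there is a holomorphic vector field $\xi$, vanishing to order at least two at $0$, with $\xi(f)=f^N$. Write $\ell=\ell_0\circ\ell_1$, where $\ell_0$ is a polynomial and $\ell_1(t)=t+O(t^N)$. Then $\ell_1$ is the time-one map of a formal vector field $t^Nk(t)\partial_t$. The time-one map $\chi$ of $k(f)\xi$ satisfies $f\circ\chi=\ell_1\circ f$. Hence the analytic equation
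\[
g\circ\Phi=\ell_0\circ f
\]
has the invertible formal solution $\Phi=\psi\circ\chi^{-1}$. By Artin's theorem \cite{Art}, a formal solution of an analytic equation can be approximated to any finite order by convergent solutions. So there is an invertible convergent solution, and it is a holomorphic equivalence.
\end{proof}

\subsection{Logarithmic foliations and the proof of rigidity}

In the remaining case $\mu$ need not vanish, but it can be removed by a smooth symmetry of $\F$.

\begin{lemma}\label{lem:correct}
Let $\F$ be as in the third statement of Proposition \ref{prop:structure}, and let $\phi$ be a smooth equivalence from $\F$ to $\G$ whose coefficient $\mu$ is flat at $0$. Then there is a smooth equivalence $\theta$ from $\F$ to itself such that $\phi\circ\theta^{-1}$ is transversely holomorphic.
\end{lemma}

\begin{proof}
By Propositions \ref{prop:mu} and \ref{prop:structure}, we have $\mu\bar f/f=m(s)$ for a smooth function $m$ defined for $s\ll0$. Outside $\{f=0\}$, formula \eqref{ab} becomes
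\[
\phi^*\eta=af\,\big(\Omega+m(s)\bar\Omega\big).
\]
On a generic real ray $\tau z_0$, $\tau>0$, the function $s$ is a positive multiple of $\log\tau$ plus a function smooth up to $\tau=0$, and $\mu\bar f/f$ is flat at $\tau=0$. So $m$ and all its derivatives are $O(e^{Ns})$ as $s\to-\infty$, for every $N$. The same is true for
\[
\gamma(s):=\int_{-\infty}^s\frac{2m(s')}{1-m(s')}\,ds' .
\]
The derivatives of $s(z)$ are bounded by negative powers of $|f|$. Hence $\gamma(s(z))$ extends to a smooth germ which is flat along $\{f=0\}$.

Write $\omega=A\,dx+B\,dy$, and let $\xi:=f\cdot(\bar A,\bar B)/(|A|^2+|B|^2)$, so that $\Omega(\xi)=1$. This vector field is smooth outside the origin, and its derivatives are bounded by negative powers of $|z|$. Define $\theta(z)$ as the value at time one of the solution of
\[
\dot Z=\gamma(s(z))\,\xi(Z),\qquad Z(0)=z .
\]
Since $\gamma(s(z))$ is flat at $0$, the map $\theta$ is defined on a punctured neighborhood of the origin, and all derivatives of $\theta-\id$ are $O(|z|^N)$ for every $N$. So $\theta$ extends to a germ of a smooth diffeomorphism.

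Along the above solution, a primitive of $\Omega$ increases by $\gamma(s(z))$. Using $ds=(\Omega+\bar\Omega)/2$, we get
\[
\theta^*\Omega=\Omega+\gamma'(s)\,ds=\frac{\Omega+m(s)\bar\Omega}{1-m(s)} .
\]
Thus $\theta$ preserves $\F$, and $(\phi\circ\theta^{-1})^*\eta$ is proportional to $\omega$. Both conclusions hold outside $\{f=0\}$, and hence everywhere by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $\phi$ be a smooth equivalence from $\F$ to $\G$, normalized as in Theorem \ref{thm:formal}. By Proposition \ref{prop:holint}, we may assume that $\F$ has no non-constant holomorphic first integral. Then $\mu$ is flat, by Proposition \ref{prop:mu}.

If the germ of $\mu$ is zero, we apply Proposition \ref{prop:dbar}. Otherwise, we apply Proposition \ref{prop:structure} to $u=|\mu|^2$. It shows that the first two conditions of Definition \ref{def:cremer} hold, and that there is an irrational saddle. Since $\F$ is not of Cremer type, some irrational saddle is linearizable. Now Lemma \ref{lem:correct} and Proposition \ref{prop:dbar} complete the proof.
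\end{proof}

\begin{corollary}\label{cor:alg}
A foliation in $\C^2$ defined by a polynomial vector field with algebraic coefficients is rigid.
\end{corollary}

\begin{proof}
All eigenvalue ratios in the reduction are algebraic. Irrational algebraic numbers are Diophantine, so all irrational saddles are linearizable by Siegel's theorem. Thus the foliation is not of Cremer type.
\end{proof}

\section{An obstruction to rigidity}\label{sec:example}

In this section we construct a saddle with a flat transverse Beltrami coefficient that cannot be removed.

\begin{theorem}\label{thm:example}
There is a saddle $\F$ which is not rigid.
\end{theorem}

We use the following known results.
\begin{itemize}
\item There is an irrational $\alpha$ such that the only holomorphic germs of diffeomorphisms of $(\C,0)$ commuting with $P(z)=e^{2\pi i\alpha}z+z^2$ are the iterates of $P$ (Cheraghi and De Zotti \cite{CD}). We fix such an $\alpha$. In particular, $P$ is not linearizable.
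\item The filled Julia set of this $P$ has empty interior. Indeed, there are no wandering domains, and a quadratic polynomial has at most one non-repelling cycle; see \cite{Mil}.
\item For every $\lambda>0$, every germ with multiplier $e^{-2\pi i\lambda}$ is conjugate to the holonomy of a saddle \eqref{saddle} (P\'erez-Marco and Yoccoz \cite{PY}).
\end{itemize}

Let $\F$ be a saddle whose holonomy on $T=\{x=1\}$ is identified with $P$. Let $\Delta$ be a small closed disc centered at $0$, such that this identification holds, and $P$ and $P^{-1}$ are univalent, on a much larger disc. We call a smooth Beltrami form $\nu$ on $\C$ \emph{admissible} if it is supported in the unit disc, $\sup|\nu|<1/2$, and $P^*\nu=\nu$ on $\Delta\cap P^{-1}(\Delta)$.

Let $\varphi_\nu$ be the solution of the corresponding Beltrami equation fixing $0$ and $1$. These maps are locally equicontinuous and depend continuously on $\nu$ \cite{AB}. The germ $g_\nu:=\varphi_\nu\circ P\circ\varphi_\nu^{-1}$ is holomorphic. We also put $P^\dagger:=\sigma\circ P^{-1}\circ\sigma$.

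\begin{lemma}\label{lem:germ}
There is an admissible form $\nu=\sum_{k\ge1}\nu_k$ such that $g_\nu$ is holomorphically conjugate neither to $P$ nor to $P^\dagger$. The forms $\nu_k$ are admissible, and have disjoint supports not containing $0$. They are constructed successively, and each can be taken arbitrarily $C^\infty$-small after a compact subset of $\C\setminus\{0\}$ containing its support has been fixed.
\end{lemma}

\begin{proof}
Points whose forward orbit leaves $\Delta$ form an open dense subset of $\Delta$, since the filled Julia set has empty interior. Points whose backward orbit leaves $\Delta$ form an open set accumulating at $0$. Indeed, otherwise the iterates of $P^{-1}$ would be uniformly bounded near $0$, and $P$ would be linearizable. So there are points arbitrarily close to $0$ whose orbits leave $\Delta$ in both directions.

Take such a point, and consider the maximal segment of its orbit lying in $\Delta$. If $B$ is a small closed disc centered at this point, then the images of $B$ along the segment are pairwise disjoint, while the image before the first one and the image after the last one miss $\Delta$. So any small Beltrami form supported in $B$ spreads along the segment to an admissible form.

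Let $\mathcal A_k$ be the set of admissible $\nu$ for which there is a univalent map $h$ on $\{|z|<1/k\}$ with $h(0)=0$, $1/k\le|h'(0)|\le k$, and $h\circ P=g_\nu\circ h$ near $0$. Define $\mathcal A_k^\dagger$ in the same way, with $P^\dagger$ in place of $P$. By compactness of normalized univalent maps, these sets are closed in the supremum norm. We have to avoid all of them. By the Koebe theorem and equicontinuity, there is $\rho_k>0$ such that, for all $\nu$ and $h$ as above, the map $h^{-1}\circ\varphi_\nu$ is defined on $\{|z|\le\rho_k\}$.

Suppose that $\nu':=\nu_1+\dots+\nu_{k-1}$ has been constructed. Choose a point as above so close to $0$ that it lies in a disc $U=\{|z|<\rho\}$, $\rho\le\rho_k$, which misses the previously used discs. Then its whole orbit segment misses them. Adjusting $\rho$ and taking $B\subset U$ small, we may assume that the images of $B$ along the segment meet neither the previous discs nor $\partial U$. Their complement in $U$ is then connected.

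Let $\zeta$ be an affine coordinate in which $B=\{|\zeta|\le1\}$. Let $\beta$ be a smooth function on $\C$ equal to $1/\zeta$ for $|\zeta|\ge1/2$. For small $\eps\in\C$, the map $\kappa_\eps:=\zeta+\eps\beta$ is a diffeomorphism of $\C$. Its Beltrami form is supported in $B$, and so spreads to an admissible form $\nu^\eps$, which tends to $0$ in $C^\infty$ as $\eps\to0$.

We claim that $\nu'+\nu^\eps\in\mathcal A_k$ for at most countably many $\eps$. For such an $\eps$, choose a corresponding map $h_\eps$, and put $\theta_\eps:=h_\eps^{-1}\circ\varphi_{\nu'+\nu^\eps}$ on $U$. This map is holomorphic near $0$ and commutes with $P$ there, so its germ is an iterate of $P$. It therefore suffices to show that the germ determines $\eps$.

Suppose that $\theta_\eps$ and $\theta_{\eps'}$ have the same germ. By analytic continuation they agree outside the images of $B$, and also near $\partial B$. The map
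\[
\kappa_{\eps'}\circ\theta_{\eps'}^{-1}\circ\theta_\eps\circ\kappa_\eps^{-1}
\]
is holomorphic on $\kappa_\eps(B)$, because $\theta_\eps$ and $\kappa_\eps$ have the same Beltrami form on $B$, and likewise for $\eps'$. Near the boundary it equals $\kappa_{\eps'}\circ\kappa_\eps^{-1}$, which is holomorphic outside $\kappa_\eps(B)$. Together they define an entire function with expansion $\zeta+(\eps'-\eps)/\zeta+\cdots$ at infinity. Hence $\eps=\eps'$, which proves the claim.

So we can take $\nu_k=\nu^\eps$, with $\eps$ as small as we like, so that $\nu'+\nu_k\notin\mathcal A_k$. If $P^\dagger$ is conjugate to $P$, the sets $\mathcal A_k^\dagger$ impose no further condition on the final germ, and we ignore them. Otherwise $\nu'+\nu_k\notin\mathcal A_k^\dagger$ automatically, since this form vanishes near $0$ and so defines a germ conjugate to $P$. Finally, we take the subsequent terms so small that the series converges in $C^\infty$, and its sum stays outside the closed sets already avoided.
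\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Fix $r>0$ so small that one turn of holonomy, in either direction, from any point of $\{|x|=1,\ |y|\le r\}$ meets $T$ only inside $\Delta$. An admissible form is carried by holonomy to this solid torus. It is then carried, along the radial lifts used in Lemma \ref{lem:leaves}, to all vertical discs in $\{0<|x|\le1,\ |y|\le r\}$. The result is a holonomy-invariant Beltrami form $c(x,y)\,d\bar y/dy$.

Let $c_k$ correspond to $\nu_k$, and let
\[
\vartheta:=dy+\lambda y(1+e)\,\frac{dx}{x}
\]
be the form defining $\F$. By \eqref{radial}, $c_k$ vanishes near both coordinate axes, so $c_k\bar\vartheta$ is smooth on the whole bidisc. In Lemma \ref{lem:germ}, we choose $\nu_k$ so small that the $C^k$-norm of $c_k\bar\vartheta$ is at most $2^{-k}$. Then $c\,\bar\vartheta$, where $c=\sum c_k$, is smooth and flat along the axes.

Let $J$ be the smooth almost complex structure near $0$ whose $(1,0)$-forms are spanned by $dx$ and $dy+c\,\bar\vartheta$. It is standard along the axes. Outside the axes, take a local holomorphic first integral $Y$ of $\F$. By holonomy invariance, $c$ comes from a Beltrami form in the variable $Y$. If $\chi$ solves the corresponding Beltrami equation, then $d\chi(Y)$ is proportional to $\vartheta+c\,\bar\vartheta$. So $(x,\chi(Y))$ is a $J$-holomorphic chart. Hence $J$ is integrable outside the axes, and by continuity everywhere.

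By the Newlander--Nirenberg theorem, there is a germ of a smooth diffeomorphism $\phi$ of $(\C^2,0)$ taking $J$ to the standard structure. The tangent planes to the leaves of $\phi(\F)$ form a smooth field of complex lines outside the origin. This field is holomorphic outside the images of the axes, and hence everywhere outside the origin. By Levi's extension theorem, it defines a holomorphic foliation $\G$. By construction, $\phi$ is a smooth equivalence from $\F$ to $\G$, and the holonomy of the separatrix $\phi(\{y=0\})$ is holomorphically conjugate to $g_\nu$.

Since $d\phi(0)$ is complex linear, Theorem \ref{thm:formal} shows that $\G$ is a saddle with the same eigenvalues as $\F$, up to a common factor, on corresponding separatrices. As $\lambda\ne1/\lambda$, a holomorphic equivalence from $\F$ to $\G$ would take $\{y=0\}$ to $\phi(\{y=0\})$. It would then conjugate $P$ to $g_\nu$.

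Complex conjugation reverses the orientation of loops in a separatrix, so the corresponding holonomy of $\sigma(\G)$ is $\sigma\circ g_\nu^{-1}\circ\sigma$. A holomorphic equivalence from $\F$ to $\sigma(\G)$ would therefore make $g_\nu$ conjugate to $P^\dagger$. Both possibilities contradict Lemma \ref{lem:germ}, so $\F$ is not rigid.
\end{proof}

\end{document}
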